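# Limit multiplicities in positive characteristic and homology of quotients of Drinfeld's space

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems going back to DeGeorge and Wallach, a complex representation outside the discrete series occurs in $L^2(\Gamma\backslash G)$ with a multiplicity that is negligible compared with the covolume. The proofs rest on positivity and say nothing about coefficients of positive characteristic. We prove the corresponding statement over every field, along every Benjamini–Schramm sequence of lattices of $PGL_n$ over a non-archimedean local field, for the representations of rank less than $n/2$. For $n=3$ this covers all non-generic representations. It follows that the mod $\ell$ Betti numbers of the surfaces uniformized by Drinfeld's space have the same asymptotics as the rational ones. In higher dimension, the first homology group of such varieties has subexponential order.

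**Contents.** 1. Introduction. 2. The example of the projective plane. 3. Representations of small rank. 4. Singular representations of other groups. 5. Quotients of Drinfeld's space. 6. Appendix: the abelianization of a lattice.

## 1. Introduction

Fix an integer $n\ge 3$ and a non-archimedean local field $K$, with ring of integers $\mathcal O$, uniformizer $\varpi$, and residue field of order $q$ and characteristic $p$. Put $G=GL_n(K)$ and $PG=PGL_n(K)$. By a *lattice* we mean a discrete, cocompact, torsion-free subgroup. A lattice $\Gamma\subset PG$ gives rise to three objects:

- the finite quotient of the Bruhat–Tits building by $\Gamma$, whose number of vertices is written $v(\Gamma)$;
- for each field $k$, the smooth representation $C^\infty(\Gamma\backslash PG,k)$;
- the smooth projective variety $X_\Gamma=\Gamma\backslash\Omega$ of dimension $d=n-1$, where $\Omega$ is Drinfeld's symmetric space [Mus].

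For a finitely generated smooth $k$-representation $\pi$ of $PG$, put
$$\operatorname{mult}(\pi,\Gamma)=\dim_k\operatorname{Hom}_{PG}\big(\pi,C^\infty(\Gamma\backslash PG,k)\big)=\dim_k\pi_\Gamma ,$$
where $\pi_\Gamma$ denotes the coinvariants.

Let $\beta_\Gamma(R)$ be the proportion of vertices $x$ modulo $\Gamma$ such that $\operatorname{dist}(x,\gamma x)\le R$ for some $\gamma\neq1$. The distance is that of the $1$-skeleton. A sequence of lattices $(\Gamma_j)$ is a *Benjamini–Schramm sequence* if $\beta_{\Gamma_j}(R)\to0$ for every $R$. When $K$ has characteristic zero, Gelander and Levit [GL] showed that this holds as soon as $v(\Gamma_j)\to\infty$.

For $k=\mathbb C$ and $\pi$ irreducible, $\operatorname{mult}(\pi,\Gamma_j)/v(\Gamma_j)$ tends to $0$ along such a sequence unless $\pi$ is a discrete series ([DW], [GL]). Sarnak and Xue [SX] initiated the study of the rate. As the discrete series of $G$ are generic, one is led to the following question.

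**Problem A.** *Let $k$ be algebraically closed of characteristic $\ell\ne0,p$, and let $\pi$ be irreducible and non-generic. Is $\operatorname{mult}(\pi,\Gamma_j)=o(v(\Gamma_j))$ along every Benjamini–Schramm sequence?*

This is an instance of the problem of Lück approximation in positive characteristic ([Lü], [Ja]). The general tools available there concern amenable groups, or pro-$\ell$ towers as in [BLLS]. The question is also related to the form of Ihara's lemma conjectured by Clozel, Harris and Taylor [CHT], and proved in certain banal cases by Yang [Ya]. That conjecture excludes non-generic subrepresentations from the non-Eisenstein part of the space attached to a congruence subgroup. It says nothing on the size of the remaining part.

Let $\Lambda$ be a field or $\mathbb Z$, and let $\mathcal S_r(\Lambda)$ be the $G$-module of locally constant, compactly supported $\Lambda$-valued functions on $\operatorname{Hom}(K^r,K^n)$. Following the idea of Howe's rank [Ho], we say that a smooth representation has *rank $\le r$* if its twist by some smooth character is a subquotient of a direct sum of copies of $\mathcal S_r(\Lambda)$. Put $\kappa=\lfloor n^2/4\rfloor$ and
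$$\varepsilon_r(m)=q^{-m(\kappa-r(n-r))}\times\begin{cases}1& n\text{ even},\\ 1/(m+1)& n\text{ odd}.\end{cases}$$
This tends to $0$ if $2r<n$, and does so exponentially if $2r+2\le n$.

**Theorem B.** *Suppose $2r<n$.*

*i) Let $k$ be any field, and $\pi$ a finitely generated smooth $k$-representation of $PG$ of rank $\le r$. There is a constant $C$ such that, for all lattices $\Gamma$ and all $m\geq1$,*
$$\operatorname{mult}(\pi,\Gamma)\le C\,v(\Gamma)\big(\varepsilon_r(m)+\beta_\Gamma(2m)\big).$$

*ii) Let $M$ be a finitely presented smooth $\mathbb Z$-representation of $PG$ of rank $\le r$. There is a constant $C$ such that, for all $\Gamma$ and all $m\ge1$,*
$$\log\big|(M_\Gamma)_{\rm tors}\big|\le C\,v(\Gamma)\big(m\,\varepsilon_r(m)+\beta_\Gamma(2m)\big).$$

**Corollary.** *Problem A has a positive answer for $n=3$. For any $n$, it has a positive answer when the Zelevinsky multisegment of $\pi$ contains a segment of length $>n/2$.*

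The theorem allows $k$ to have characteristic $p$. The lattices need not be congruence subgroups, nor nested, nor even commensurable. For principal congruence subgroups and $2r+2\le n$, we obtain an explicit power saving in 3.4.

We now turn to $X_\Gamma$. When $K$ has characteristic zero, its complex points form a compact quotient of the complex ball; Mumford's fake projective plane [Mum] is an example. For such manifolds one expects that Betti numbers over any field are negligible outside the middle degree [Lü], and that torsion grows subexponentially [BV].

The methods of [ABFG] require cusps. Those of [Fr], [FMW] and [Sl] treat the first homology in higher rank, whereas the ball has rank one. Scholze's theorem [Sch] controls the cohomology mod $\ell$ along $\ell$-power congruence towers. The next theorem holds along arbitrary Benjamini–Schramm sequences.

Cohomology is always geometric étale cohomology, and $\ell$ is now a prime invertible in $K$. We write $H_1(X_\Gamma)$ for the maximal abelian quotient of the geometric fundamental group, with its $p$-part removed if $K$ has characteristic $p$.

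**Theorem C.** *Let $(\Gamma_j)$ be a Benjamini–Schramm sequence and put $X_j=X_{\Gamma_j}$. The following estimates hold, uniformly in $\ell$.*

*i) $\dim H^1(X_j,\mathbb F_\ell)=o(v(\Gamma_j))$.*

*ii) If $d=2$, then $\dim H^i(X_j,\mathbb F_\ell)/\chi(X_j)$ tends to $1$ for $i=2$ and to $0$ for $i\neq2$.*

*iii) If $d\ge3$, then $\log|H_1(X_j)|=o(v(\Gamma_j))$.*

*iv) If $2i\le d$ and $\ell\ne p$, the image of $H^i(X_j,\mathbb F_\ell)$ in $H^i(\Omega,\mathbb F_\ell)$ has dimension $o(v(\Gamma_j))$. The same bound holds for the rank of $(\sigma-1)^i$ on $H^i(X_j,\mathbb F_\ell)$, for $\sigma$ in the inertia group of $K$.*

Several cases are left open. For $n\ge4$ we do not solve Problem A in general when all segments have length $\le n/2$. For surfaces we bound the number of generators of $H_1(X_j)$, but not its order. For $d\geq3$ we do not bound the full Betti numbers in degrees $2,\dots,d-1$.

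The proof of Theorem B i) has two steps. Let $o$ be the standard vertex. Let $W\subset\pi$ be a finite-dimensional, $GL_n(\mathcal O)$-stable generating subspace, and put $W_x=gW$ for $x=go$. Let $B(x,m)$ be the set of vertices at distance $\le m$ from $x$, and set
$$b_m=|B(o,m)|,\qquad a_m=\dim\sum_{x\in B(o,m)}W_x .$$

**Proposition 1.1.** *For every lattice $\Gamma$,*
$$\operatorname{mult}(\pi,\Gamma)\le v(\Gamma)\Big(\frac{a_m}{b_m}+\beta_\Gamma(2m)\dim W\Big).$$

As in [DW] and [SX], we restrict automorphic forms to large balls. The trace inequality of those papers is replaced by Shearer's inequality [CGFS], which makes sense over any field. Proposition 1.1 is a linear version of the bound of sofic entropy by naive entropy [Bu]. What makes it useful here is that balls in higher rank are large enough.

**Proposition 1.2.** *If $\pi$ has rank $\le r$ with $2r<n$, then $a_m/b_m=O(\varepsilon_r(m))$.*

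Part 2 proves Proposition 1.1 and treats the simplest case, that of functions on $\mathbb P^2(K)$. Part 3 proves Proposition 1.2, the bound on torsion and the corollary. Part 4, which is not used afterwards, gives a variant for other groups. Part 5 proves Theorem C. It needs a bound on $\Gamma^{\rm ab}$, which is obtained in the appendix by known methods.

## 2. The example of the projective plane

### 2.1 Statement

**Theorem 2.1.1.** *Let $n=3$ and $\pi=C^\infty(\mathbb P^2(K),k)$, with $k$ any field. For all $\Gamma$ and $m$,*
$$\operatorname{mult}(\pi,\Gamma)\le (q^2+q+1)\,v(\Gamma)\Big(\frac1{m+1}+\beta_\Gamma(2m)\Big).$$

The left side is the dimension of the space of $\Gamma$-invariant, finitely additive, $k$-valued measures on $\mathbb P^2(K)$. In the next two sections $n$ is arbitrary.

### 2.2 Shearer's inequality

Let $Y$ be a finite set. A real function $f$ on the subsets of $Y$ is *submodular* if $f(S\cup T)+f(S\cap T)\le f(S)+f(T)$. We always assume in addition that $f$ is non-decreasing and that $f(\emptyset)=0$. We shall use two examples: the dimension of a sum of subspaces indexed by $S$, and the Shannon entropy of a family of random variables indexed by $S$.

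**Lemma 2.2.1.** *Let $f$ be submodular, with $f(\{y\})\le a$ for all $y$. Let $S$ be a random subset of $Y$, and let $\tau>0$. Then*
$$f(Y)\le \tau^{-1}\,\mathbb E f(S)+a\cdot\big|\{y:\mathbb P(y\in S)<\tau\}\big| .$$

*Proof.* Order $Y$, and put $c_y=f(Y_{\le y})-f(Y_{<y})$. Then $0\le c_y\le a$ and $\sum_yc_y=f(Y)$. Submodularity gives
$$f(S)=\sum_{y\in S}\big(f(S_{\le y})-f(S_{<y})\big)\ \ge\ \sum_{y\in S}c_y .$$
Hence $\mathbb Ef(S)\ge\sum_yc_y\,\mathbb P(y\in S)$. So the $c_y$ with $\mathbb P(y\in S)\geq\tau$ have sum at most $\tau^{-1}\mathbb Ef(S)$, and each of the others is at most $a$. ∎

Now let $Y$ be the set of vertices modulo $\Gamma$. For $z=\Gamma x$, let $S_z\subset Y$ be the image of $B(x,m)$.

**Corollary 2.2.2.** *If $f$ is submodular, $f(\{y\})\le a$ for all $y$, and $f(S_z)\le A$ for all $z$, then*
$$f(Y)\le v(\Gamma)\big(A/b_m+a\,\beta_\Gamma(2m)\big).$$

*Proof.* Take $S=S_z$ with $z$ uniformly distributed. We have $y\in S_z$ if and only if $z\in S_y$, so $\mathbb P(y\in S)=|S_y|/v(\Gamma)$.

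Write $y=\Gamma x$. If two distinct vertices of $B(x,m)$ are related by $\gamma\in\Gamma$, then $\operatorname{dist}(x,\gamma x)\le2m$. Thus $|S_y|=b_m$ for all but at most $\beta_\Gamma(2m)v(\Gamma)$ elements $y$. Apply the lemma with $\tau=b_m/v(\Gamma)$. ∎

**2.2.3** *Proof of Proposition 1.1.* The image $\overline W_y$ of $W_x$ in $\pi_\Gamma$ depends only on $y=\Gamma x$, and these images span $\pi_\Gamma$. Apply 2.2.2 to $f(S)=\dim\sum_{y\in S}\overline W_y$. We may take $a=\dim W$, and also $A=a_m$ since $PG$ is transitive on vertices. ∎

### 2.3 The volume of balls

Every vertex $x$ is represented by an $\mathcal O$-lattice $L\supset\mathcal O^n$ with $L/\mathcal O^n\simeq\bigoplus_i\mathcal O/\varpi^{\mu_i}$, for a unique $\mu=(\mu_1\ge\dots\ge\mu_n=0)$. We call $\mu$ the *position* of $x$. One has $\operatorname{dist}(o,x)=\mu_1$. Put
$$\|\mu\|=\sum_{i<j}(\mu_i-\mu_j)=\sum_i(n+1-2i)\mu_i .$$
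By [Ma, V.2], the number $N(\mu)$ of vertices in position $\mu$ satisfies
$$q^{\|\mu\|}\le N(\mu)\le n!\,q^{\|\mu\|}.\tag{2.3.1}$$
In particular $\log b_m=O(m)$.

**Lemma 2.3.2.** *One has $b_m\ge q^{m\kappa}$ if $n$ is even, and $b_m\ge(m+1)q^{m\kappa}$ if $n$ is odd.*

*Proof.* Let $s=\lfloor n/2\rfloor$. Take the first $s$ entries of $\mu$ equal to $m$ and the last $s$ equal to $0$. If $n$ is odd, the middle entry can be any integer in $[0,m]$, and its coefficient in $\|\mu\|$ is zero. In all cases $\|\mu\|=ms(n-s)=m\kappa$. ∎

For each $x\in B(o,m)$ we choose $g_x\in G$ such that
$$x=g_xo,\qquad \varpi^m\mathcal O^n\subset g_x\mathcal O^n\subset\mathcal O^n .\tag{2.3.3}$$

### 2.4 Proof of the theorem

Let $W$ be the space of functions that factor through $\mathbb P^2(\mathcal O/\varpi)$. It has dimension $q^2+q+1$. It generates $\pi$, because every fibre of $\mathbb P^2(K)\to\mathbb P^2(\mathcal O/\varpi^e)$, for $e\geq1$, is a translate of a residue disc.

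By (2.3.3), conjugation by $g_x^{-1}$ sends $1+\varpi^{m+1}M_3(\mathcal O)$ into $1+\varpi M_3(\mathcal O)$. So for $x\in B(o,m)$, the functions in $W_x$ factor through $\mathbb P^2(\mathcal O/\varpi^{m+1})$. Therefore
$$a_m\le(q^2+q+1)q^{2m},\qquad\text{while}\qquad b_m\ge(m+1)q^{2m}.$$
Proposition 1.1 gives the result. ∎

The exponential rates of $a_m$ and $b_m$ agree here, and the whole saving comes from the factor $m+1$. This factor is absent for $PGL_2$.

## 3. Representations of small rank

### 3.1 Induced representations

Let $P_r\subset G$ be the stabilizer of $K^r\subset K^n$. Its Levi quotient is $GL_r(K)\times GL_{n-r}(K)$.

**Lemma 3.1.1.** *Let $\sigma$ be a smooth $\Lambda$-representation of $GL_r(K)$ and $\chi$ a smooth character of $K^\times$. Then every subquotient of $\operatorname{Ind}_{P_r}^G(\sigma\otimes\chi\circ\det)$ has rank $\le r$.*

*Proof.* After a twist we may assume $\chi=1$. The representation $\sigma$ is a quotient of a direct sum of modules $\Lambda[GL_r(K)/H]$ with $H$ compact open. Induction from $P_r$ is exact and commutes with direct sums, since $G/P_r$ is compact and $G\to G/P_r$ has a continuous section. So we may assume $\sigma=\Lambda[GL_r(K)/H]$.

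The induced representation is then $C_c^\infty(G/Q,\Lambda)$, where $Q$ is the inverse image of $H$ under $P_r\to GL_r(K)$. Now $G/Q$ is the quotient by $H$ of the open set of injective maps in $\operatorname{Hom}(K^r,K^n)$. Extension by zero embeds $C_c^\infty(G/Q,\Lambda)$ in $\mathcal S_r(\Lambda)$. ∎

**3.1.2** *Theorem B implies its corollary.* We use the classification of [Vi] and [MS]. Every irreducible $k$-representation of $G$ has the form $Z(\Delta_1,\dots,\Delta_t)$ for a unique multiset of supercuspidal segments. It is a subquotient of $Z(\Delta_1)\times\dots\times Z(\Delta_t)$, in any order, and it is generic exactly when all segments have length $1$.

A segment $\Delta$ of length $h>n/2$ must consist of characters of $K^\times$, and then $Z(\Delta)$ is a character of $GL_h(K)$. Put this segment last. Lemma 3.1.1 shows that the representation has rank $\le n-h<n/2$. In Theorem B i), let first $j$ and then $m$ tend to infinity.

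When $n=3$, every non-generic representation has a segment of length $\geq2>n/2$. ∎

### 3.2 The span of a ball

Write $\mathsf M=\operatorname{Hom}(\mathcal O^r,\mathcal O^n)$. For $e\ge1$ and $m\geq0$, let $\mathcal S^{e,m}\subset\mathcal S_r(\Lambda)$ be the module of functions that are

- supported in $\varpi^{-e}\mathsf M$,
- invariant under translation by $\varpi^{m+e}\mathsf M$,
- invariant under right multiplication by $H_e=1+\varpi^{2e}M_r(\mathcal O)$.

For $m=0$ the third condition follows from the first two. Hence $\mathcal S_r(\Lambda)=\bigcup_e\mathcal S^{e,0}$. Note that $H_e$ does not depend on $m$.

**Lemma 3.2.1.** *i) For $x\in B(o,m)$, one has $g_x\mathcal S^{e,0}\subset\mathcal S^{e,m}$.*

*ii) The module $\mathcal S^{e,m}$ has a basis consisting of characteristic functions of disjoint sets. If $2r\le n$, its rank is at most $C_e\,q^{mr(n-r)}$, with $C_e$ independent of $m$ and $\Lambda$.*

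*Proof.* i) By (2.3.3), $\varpi^m\mathsf M\subset g_x\mathsf M\subset\mathsf M$. This gives the first two conditions. The third is preserved because the left and right actions commute.

ii) A basis is indexed by the $H_e$-orbits in
$$\varpi^{-e}\mathsf M/\varpi^{m+e}\mathsf M\simeq\operatorname{Hom}\big(\mathcal O^r,(\mathcal O/\varpi^{m'})^n\big),\qquad m'=m+2e .$$
Since $\mathcal O$ is local, two maps from $\mathcal O^r$ with the same image differ by an element of $GL_r(\mathcal O)$. So the number of orbits is at most $[GL_r(\mathcal O):H_e]$ times the number of submodules of $(\mathcal O/\varpi^{m'})^n$ generated by $r$ elements.

These submodules correspond to the vertices in position $(\mu_1,\dots,\mu_r,0,\dots,0)$ with $\mu_1\le m'$. For $i\le r$ we have $n+1-2i\ge1$. By (2.3.1), the number of these vertices is therefore at most
$$n!\prod_{i=1}^r\ \sum_{\mu_i=0}^{m'}q^{(n+1-2i)\mu_i}\ \le\ n!\,2^r\,q^{m'r(n-r)} .$$
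This proves the bound. ∎

**3.2.2** *Proof of Proposition 1.2 and of Theorem B i).* Twisting by a character does not change the subspaces $W_x$. So we may view $\pi$ as a quotient of a $G$-submodule $\widetilde\pi$ of a direct sum of copies of $\mathcal S_r(k)$.

Lift $W$ to a finite-dimensional subspace $\widetilde W\subset\widetilde\pi$. It lies in $(\mathcal S^{e,0})^{s}$ for some $e$ and $s$. The space $\sum_{x\in B(o,m)}W_x$ is the image of $\sum_xg_x\widetilde W$, which is contained in $(\mathcal S^{e,m})^s$. Hence
$$a_m\le s\,C_e\,q^{mr(n-r)}.$$
With Lemma 2.3.2 this gives $a_m/b_m\le sC_e\,\varepsilon_r(m)$. Theorem B i) now follows from Proposition 1.1. ∎

**Remark 3.2.3.** Suppose $\pi=M\otimes k$, with $M$ a finitely generated $\mathbb Z$-representation of rank $\le r$. The argument can then be run over $\mathbb Z$, because a subquotient of $\mathbb Z^D$ is generated by $D$ elements. The constant $C$ is thus independent of $k$.

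### 3.3 Torsion

We now apply Shearer's inequality to entropy in place of dimension.

**3.3.1** *Patterns.* Fix an integer $L\geq2$, and cut $\mathbb R/\mathbb Z$ into the $L$ arcs $[i/L,(i+1)/L)$. Let $A$ be an abelian group with a finite family of generators indexed by $\mathcal E$. The *pattern* of a character $\chi:A\to\mathbb R/\mathbb Z$ is the map $\mathcal E\to\mathbb Z/L$ recording the arc that contains the value of $\chi$ on each generator.

**Lemma 3.3.2.** *Suppose that the kernel of $\mathbb Z^{\mathcal E}\to A$ is generated by vectors of $\ell^1$-norm $<L$. Then $|A_{\rm tors}|$ is at most the number of patterns.*

*Proof.* Let $\chi$ and $\chi'$ have the same pattern. The values of $\chi-\chi'$ on the generators lift to real numbers of absolute value $<1/L$. The resulting linear form on $\mathbb Z^{\mathcal E}$ takes an integer value of absolute value $<1$ on each of the given relations, so it vanishes on them.

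Thus $\chi-\chi'$ lifts to a homomorphism $A\to\mathbb R$, and so it kills $A_{\rm tors}$. Since every character of $A_{\rm tors}$ extends to $A$, the lemma follows. ∎

**3.3.3** *Proof of Theorem B ii).* Choose a finite $GL_n(\mathcal O)$-stable set $E$ of generators of $M$, and put $E_x=gE$ for $x=go$. Let $\widetilde{\mathcal E}$ be the set of pairs $(x,w)$ with $w\in E_x$. To say that $M$ is finitely presented means that the kernel of $\mathbb Z[\widetilde{\mathcal E}]\to M$ is generated by the translates of finitely many vectors. Choose $L$ larger than their $\ell^1$-norms.

For every $\Gamma$, Lemma 3.3.2 then applies to $A=M_\Gamma$ and $\mathcal E=\Gamma\backslash\widetilde{\mathcal E}$. Choose one of the patterns uniformly at random. For $S\subset Y$, let $f(S)$ be the entropy of its restriction to the generators lying over $S$. The function $f$ is submodular, and
$$\log|(M_\Gamma)_{\rm tors}|\le f(Y),\qquad f(\{y\})\le|E|\log L .$$
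Moreover $f(S_z)\le\log\Pi_m$, where $\Pi_m$ is the number of patterns that arbitrary characters of $M$ can have on the generators lying over $B(o,m)$. It remains to bound $\Pi_m$.

As in 3.2.2, write a twist of $M$ as a quotient of a submodule $\widetilde M$ of a sum of copies of $\mathcal S_r(\mathbb Z)$. Lift each $w\in E$ to $\widetilde w\in\widetilde M\cap(\mathcal S^{e,0})^s$. Identify $(\mathcal S^{e,m})^s$ with $\mathbb Z^D$ through its basis of characteristic functions, so that $D\le sC_eq^{mr(n-r)}$.

The generators over $B(o,m)$ lift to $|E|b_m$ vectors $u=\pm g_x\widetilde w$ of $\mathbb Z^D$. Up to sign, their coordinates are values of the finitely many functions $\widetilde w$. Hence $\|u\|_1=O(D)$.

A character of $M$ pulls back to $\widetilde M\cap\mathbb Z^D$, and then extends to $\mathbb Z^D$. It is therefore given by pairing with some $\theta\in[0,1]^D$. Its pattern depends only on the face containing $\theta$ in the arrangement of hyperplanes
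$$\langle\theta,u\rangle=i/L,\qquad |i|\le L\|u\|_1 .$$
The number $h$ of these hyperplanes is $O(b_mD)$, so $\log h=O(m)$. An arrangement of $h$ hyperplanes in $\mathbb R^D$ has at most $\sum_{i\le D}2^i\binom hi\le(2h+1)^D$ faces.

We conclude that $\log\Pi_m=O(m\,q^{mr(n-r)})$. Corollary 2.2.2 and Lemma 2.3.2 finish the proof. ∎

When $n=2r+1$, the quantity $m\,\varepsilon_r(m)$ does not tend to $0$. This is why surfaces are excluded from Theorem C iii).

### 3.4 Congruence subgroups

Take $K=\mathbb Q_p$. Let $\mathbf G$ be a $\mathbb Q$-form of $PGL_n$ that is compact over $\mathbb R$ and split over $\mathbb Q_p$. Fix a $\mathbb Z[1/p]$-lattice in its Lie algebra $\mathfrak g$. For $N$ large and prime to $p$, the elements of $\mathbf G(\mathbb Q)$ that stabilize it and act trivially modulo $N$ form a lattice $\Gamma(N)\subset PG$.

**Corollary 3.4.1.** *Let $\pi$ and $M$ be as in Theorem B, and put $\delta=\kappa-r(n-r)$. Then*
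$$\frac{\operatorname{mult}(\pi,\Gamma(N))}{v(\Gamma(N))}=O(N^{-\delta}),\qquad \frac{\log|(M_{\Gamma(N)})_{\rm tors}|}{v(\Gamma(N))}=O(N^{-\delta}\log N).$$
*If $n$ is odd, both bounds may be divided by $\log N$.*

*Proof.* Let $1\neq\gamma\in\Gamma(N)$, and put $u=n^2-1-\operatorname{tr}(\gamma\,|\,\mathfrak g)$. Since $\gamma\equiv1$ modulo $N$ and $\det(\gamma\,|\,\mathfrak g)=1$, we have $u\in N^2\mathbb Z[1/p]$. Since $\mathbf G(\mathbb R)$ is compact, $0<u\le2n^2$. Finally, $|u|_p\le p^{\operatorname{dist}(x,\gamma x)}$ for every vertex $x$.

Hence $p^{\operatorname{dist}(x,\gamma x)}\ge N^2/(2n^2)$. Take the largest $m$ with $p^{2m}<N^2/(2n^2)$. Then $\beta_{\Gamma(N)}(2m)=0$ and $p^m\asymp N$, and Theorem B gives the bounds. ∎

No relation is required between $N$ and the characteristic of $k$.

## 4. Singular representations of other groups

In this part $\mathcal G$ is a totally disconnected locally compact group, and $U\simeq K^a$ is a closed subgroup. The field $k$ is algebraically closed of characteristic $\ne p$. We identify the smooth $k$-valued characters of $U$ with $K^a$, by means of a character of $K$ of conductor $\mathcal O$.

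The *spectrum* of a smooth representation $\pi$ is the set of characters $\psi$ whose twisted coinvariants $\pi_{U,\psi}$ are non-zero. We call $\pi$ *singular* if the closure of its spectrum has Haar measure zero.

For example, suppose that $K$ has characteristic $\neq2$, and let $V$ be a quadratic space of even dimension $<g$. Every subquotient of the Weil representation of $Sp_{2g}(K)$ on $C_c^\infty(V^g,k)$ is singular for the Siegel unipotent radical, since its spectrum consists of degenerate symmetric matrices.

A sequence of lattices in $\mathcal G$ is Benjamini–Schramm if, for each compact $Q\subset\mathcal G$, the proportion of points $\Gamma_jh$ with $h^{-1}\Gamma_jh\cap Q\not\subset\{1\}$ tends to $0$.

**Theorem 4.1.** *If $\pi$ is finitely generated and singular, then $\dim\pi_{\Gamma_j}=o(\operatorname{vol}(\Gamma_j\backslash\mathcal G))$ along every Benjamini–Schramm sequence.*

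*Proof.* Let $W$ be a finite-dimensional generating subspace, fixed by a compact open subgroup $J$. Choose coordinates such that $\mathcal O^a\subset U\cap J$. Put $U_m=\varpi^{-m}\mathcal O^a$, with $m$ so large that $U\cap J\subset U_m$. Let $F$ be a set of representatives of $U_m/(U\cap J)$.

The span of $U_mW$ is the direct sum of the spaces $e_\chi W$. Here $\chi$ runs over the characters of $U_m/\mathcal O^a$, and $e_\chi$ is the associated idempotent. Suppose $e_\chi w\ne0$. We can extend $\chi$ successively to characters $\chi'$ of $U_{m+1},U_{m+2},\dots$ with $e_{\chi'}w\ne0$. The limit $\psi$ is a character of $U$, and $w$ has non-zero image in $\pi_{U,\psi}$.

Thus $\chi$ is the class modulo $\varpi^m$ of a point of the spectrum lying in $\mathcal O^a$. Since $\pi$ is singular, there are $o(q^{ma})$ such classes. As $|F|\asymp q^{ma}$, we get
$$\delta_m:=|F|^{-1}\dim\sum_{u\in F}uW\longrightarrow0 .$$

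Now put $Y=\Gamma\backslash\mathcal G/J$. For $S\subset Y$, let $f(S)$ be the dimension of the subspace of $\pi_\Gamma$ spanned by the $hW$ with $\Gamma hJ\in S$. Choose $\Gamma g$ at random in $\Gamma\backslash\mathcal G$, and let $S=\{\Gamma guJ:u\in F\}$. Then $f(S)\le\delta_m|F|$.

A point $y=\Gamma hJ$ lies in $S$ exactly when $\Gamma g$ lies in one of the sets $\Gamma hJu^{-1}$. Each of these has probability $1/|Y|$, because $\Gamma$ is torsion-free. They are pairwise disjoint if $h^{-1}\Gamma h\cap JU_mJ=\{1\}$.

Lemma 2.2.1 with $\tau=|F|/|Y|$ therefore gives $\limsup_j\dim\pi_{\Gamma_j}/|Y|\le\delta_m$. Let $m$ tend to infinity. ∎

## 5. Quotients of Drinfeld's space

### 5.1 The cohomology of $\Omega$

We view $\Omega$ as the space of hyperplanes that contain no $K$-rational line. For $0\le i\le d$, consider the locally constant $\mathbb Z$-valued functions on the space of flags $V_1\subset\dots\subset V_i$ in $K^n$, with $\dim V_a=a$. Let $\mathrm{St}_i$ be their quotient by the span of the functions that do not depend on one of the steps.

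By Lemma 3.1.1, $\mathrm{St}_i$ has rank $\le i$. We use the following known facts.

(a) For $N$ prime to $p$, there is a $PG$-equivariant isomorphism $H^i(\Omega,\mathbb Z/N)\simeq\operatorname{Hom}(\mathrm{St}_i,\mathbb Z/N)$, and inertia acts trivially on this group. The computation is due to Schneider and Stuhler [SS]. The Galois-equivariant form used here is the Poincaré dual of the statement with compact supports in [Da].

(b) If $K$ has characteristic zero, the isomorphism holds for $i=1$ and every $N$. Indeed, by Junger [Ju], the Picard group of $\Omega$ vanishes and its group of units modulo constants is $\operatorname{Hom}(\mathrm{St}_1,\mathbb Z)$. One concludes by Kummer theory, since $\mathrm{St}_1$ is free over $\mathbb Z$.

(c) The representations $\mathrm{St}_i$ are finitely presented [SS, §6, Theorem 8].

(d) The representation $\mathrm{St}_1\otimes\mathbb C$ is irreducible and, as $n\ge3$, not unitarizable [BW, X.4 and XI.4].

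Since $C^\infty(\Gamma\backslash PG,\mathbb C)$ is unitary, (d) implies that the finitely generated group $(\mathrm{St}_1)_\Gamma$ is finite. The group $\Gamma^{\rm ab}$ is finite by Kazhdan's property (T).

### 5.2 Proof of Theorem C

The covering $\Omega\to X_\Gamma$ gives a spectral sequence
$$H^a\big(\Gamma,H^b(\Omega,\mathbb Z/N)\big)\Longrightarrow H^{a+b}(X_\Gamma,\mathbb Z/N).$$
By (a) and (b), for every $N$ invertible in $K$ we obtain an exact sequence
$$0\to\operatorname{Hom}(\Gamma^{\rm ab},\mathbb Z/N)\to H^1(X_\Gamma,\mathbb Z/N)\to\operatorname{Hom}\big((\mathrm{St}_1)_\Gamma,\mathbb Z/N\big).\tag{5.2.1}$$

i) Take $N=\ell$. The left term of (5.2.1) has dimension $o(v(\Gamma_j))$ by Proposition 6.1 below. The right term has dimension $\operatorname{mult}(\mathrm{St}_1\otimes\mathbb F_\ell,\Gamma_j)$, and Theorem B i) applies with $r=1$. The estimate is uniform in $\ell$ by Remark 3.2.3.

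ii) For $d=2$, the topological Euler characteristic is $\chi(X_\Gamma)=(q-1)^2(q+1)\,v(\Gamma)$, by [Mum]. It tends to infinity along the sequence. By i) and Poincaré duality, the Betti numbers in degrees $0,1,3,4$ are $o(\chi(X_j))$. The assertion in degree $2$ follows from the Euler characteristic.

iii) Letting $N$ vary in (5.2.1) gives
$$|H_1(X_\Gamma)|\le|\Gamma^{\rm ab}|\cdot|(\mathrm{St}_1)_\Gamma| .$$
The first factor is subexponential by Proposition 6.1. For the second, use (c) and Theorem B ii) with $r=1$. Since $n\geq4$, we have $m\,\varepsilon_1(m)\to0$.

iv) The image in question lies in $H^i(\Omega,\mathbb F_\ell)^\Gamma$, which has dimension $\operatorname{mult}(\mathrm{St}_i\otimes\mathbb F_\ell,\Gamma)$. Theorem B i) and Remark 3.2.3 apply because $2i<n$.

Let $F^0\supset F^1\supset\dots\supset F^{i+1}=0$ be the filtration of $H^i(X_\Gamma,\mathbb F_\ell)$ given by the spectral sequence. By (a), $\sigma-1$ sends $F^a$ into $F^{a+1}$. Hence $(\sigma-1)^i$ factors through $F^0/F^1$, which is the image just bounded. ∎

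## 6. Appendix: the abelianization of a lattice

The result below belongs to the circle of ideas of Frączyk, Mellick and Wilkens [FMW]. For torsion in higher rank locally symmetric spaces see Slutsky [Sl], and for homology mod $2$ of building quotients see [Fr]. We claim no novelty for the method, and include a proof of the form that we need.

**Proposition 6.1.** *There is a constant $C$ such that, for every lattice $\Gamma\subset PG$ and every $R\geq C$, both the minimal number of generators of $\Gamma^{\rm ab}$ and $\log|(\Gamma^{\rm ab})_{\rm tors}|$ are at most*
$$C\,v(\Gamma)\big(R^{2-n}\log^2R+\beta_\Gamma(5R)\log R\big).$$
*In particular, both are $o(v(\Gamma_j))$ along a Benjamini–Schramm sequence.*

*Proof.* Realize the building as the space of norms of volume $1$ on $K^n$. Two points $x,y$ have a relative position $\mu_1\ge\dots\ge\mu_n$, now normalized to have sum $0$. Put
$$\rho(x,y)=\|\mu\|=2\sum_{i=1}^{n-1}(\mu_1+\dots+\mu_i)=2\sum_{i=1}^{n-1}\ \sup_{0\neq w\in\bigwedge^iK^n}\log_q\frac{|w|_y}{|w|_x}.$$
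The first expression shows that $\rho$ is symmetric and that $\rho\ge\operatorname{dist}$ on vertices. The last shows that $\rho$ satisfies the triangle inequality. It also shows that $\rho$-balls are convex, because $y\mapsto\log|w|_y$ is a maximum of affine functions on each apartment.

The number of vertex positions $\mu$ with $R-(n-1)<\|\mu\|\le R$ is $\asymp R^{n-2}$. By (2.3.1), the number $V(R)$ of vertices in a closed $\rho$-ball of radius $R$ about a vertex therefore satisfies
$$V(R)\asymp R^{n-2}q^R .$$

Fix $c$ larger than the $\rho$-diameter of a chamber. Put $t=(n-2)\log R$ and $\lambda=t/V(R)$. Call a vertex *admissible* if every $\gamma\neq1$ moves it by more than $2R+2c$ for $\rho$. Select each $\Gamma$-orbit of admissible vertices independently with probability $\lambda$. Let $S$ be the union of the selected orbits, and $T$ the set of vertices at $\rho$-distance $>R$ from $S$.

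The open $\rho$-balls of radius $R+c$ about the points of $S$, together with those of radius $c$ about the points of $T$, form a locally finite convex cover of the building. Its nerve is contractible, and $\Gamma$ acts freely on it. Let $e$ be the number of orbits of edges of the nerve.

Then $\Gamma^{\rm ab}$ is generated by $e$ elements. Its torsion is that of the quotient of $\mathbb Z^e$ by the boundaries of triangles, so it has order at most $4^e$ by Lemma 3.3.2. It remains to bound the expectation of $e$.

Two distinct admissible vertices at $\rho$-distance at most $2R+2c$ lie in different orbits. So the edges joining two points of $S$ contribute at most
$$v(\Gamma)\,\lambda^2\,V(2R+2c)=O\big(v(\Gamma)\,t^2R^{2-n}\big).$$

Suppose that every $\gamma\ne1$ moves the vertex $x$ by more than $5R$, where $R\geq 2c$. Then the $V(R)$ vertices within $\rho$-distance $R$ of $x$ are admissible and pairwise inequivalent. Hence $\mathbb P(x\in T)\le\exp(-t)$, and
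$$\mathbb E\,|\Gamma\backslash T|\le v(\Gamma)\big(R^{2-n}+\beta_\Gamma(5R)\big).$$

For any two vertices $x,y$, the events $x\in T$ and $y\in S$ are either independent or incompatible. So the edges with an endpoint in $T$ contribute at most
$$\big(V(2c)+\lambda V(R+2c)\big)\,\mathbb E\,|\Gamma\backslash T|=O(t)\,\mathbb E\,|\Gamma\backslash T| .$$
Adding the two contributions gives the stated bound for $\mathbb E\,e$, and hence for some choice of $S$. ∎
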